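# Decoupling modulo prime powers and the mean square of $L(\tfrac12+it,\chi)$ along thin cosets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a power of a fixed prime $p\ge5$. We show that the mean square of Dirichlet $L$-functions of conductor $q$, over any coset of the characters modulo $d$, is $O(\log q)$ once $d\ge q^{3/10+\varepsilon}$. Integration over a bounded range of $t$ gives an asymptotic formula. The proof applies $p$-adic decoupling to theta functions on a space of lattices.

## 1. Introduction

This paper concerns the mean square of Dirichlet $L$-functions over a coset of a small group of characters. Fix a prime $p\ge5$. Let $q$ and $d$ be powers of $p$ with $d<q$, let $\chi$ be a primitive character modulo $q$, and put
$$I(t;\chi,d)=\frac1{\varphi(d)}\sum_{\psi \bmod d}\bigl|L(\tfrac12+it,\chi\psi)\bigr|^2 .$$
Our main results are the following. Both are uniform in $\chi$ and $d$.

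**Theorem 2.** *Let $\varepsilon>0$. If $d\ge q^{3/10+\varepsilon}$, then*
$$I(t;\chi,d)=O(\log q),$$
*uniformly for $t$ in a bounded interval.*

**Theorem 3.** *For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $d\ge q^{3/10+\varepsilon}$ and $\phi$ is the Fourier transform of a fixed function in $C_c^\infty(\mathbb R)$, then*
$$\int I(t;\chi,d)\,|\phi(t)|^2dt=\Bigl(1-\frac1p\Bigr)\log q\int|\phi(t)|^2dt+c_\phi+O(q^{-\delta}),\tag{1.1}$$
*where $c_\phi$ depends only on $\phi$ and $p$. For fixed $A<B$ one has, as $q\to\infty$,*
$$\int_A^B I(t;\chi,d)\,dt\sim\Bigl(1-\frac1p\Bigr)(B-A)\log q .\tag{1.2}$$

The method of Heath-Brown [HB] gives $I(0;\chi,d)\ll q^\varepsilon(1+(q/d^3)^{1/2})$, which has Lindelöf strength for $d\ge q^{1/3}$. See [MW] and [PY] for the use of moments along cosets. Garcia and Young [GY] proved an asymptotic formula for $d\ge q^{2/5+\varepsilon}$, at $t=0$ and without integration (see the Remark in Section 9). To my knowledge, no published bound of Lindelöf strength reaches below the exponent $1/3$.

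The corresponding problem for $\zeta(\frac12+it)$ concerns short intervals in $t$. There Heath-Brown and Huxley [HH] reached the exponent $7/22$, and Bourgain and Watt [BW] proved the analogue of Theorem 2 with exponent $1273/4053$. For comparison,
$$\frac13=0.3333\ldots,\qquad \frac7{22}=0.3181\ldots,\qquad\frac{1273}{4053}=0.3140\ldots,\qquad \frac3{10}=0.3 .$$
Keeping one term in Theorem 2 gives $L(\frac12,\chi)\ll q^{3/20+\varepsilon}$; the exponent of Milićević [Mi] is $0.1645\ldots$.

The argument has the overall shape of the Bombieri–Iwaniec method [BI]. A sum is cut into arcs, which for us are residue classes. One proves a moment inequality (the first spacing problem) and counts coincidences between arcs (the second spacing problem). Decoupling was introduced into this method in [B] and [BW]. As in [BW], we join the two spacing problems by Hölder's inequality with a high moment.

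Here the moments are taken over a space of affine lattices, on which a short character sum is a theta function (compare [Ma]). Small elements of the affine group multiply the pieces of the sum by the values of an arbitrary quartic phase. This lets us decouple the sum in $L^{20}$, and its products with its own shifts in $L^{12}$. Both inequalities are normalized by local $L^2$ masses, in the spirit of refined decoupling [GIOW] and of the weights in [Wo]. They remain valid on arcs so long that the second spacing problem becomes elementary.

Sections 2–4 prove the moment inequalities. Sections 5–8 apply them to character sums, giving Theorem 1. Section 9 deduces Theorems 2 and 3.

Implied constants may depend on $p$ and $\varepsilon$. We write $e(x)=e^{2\pi ix}$, and $e_p$ for the character of $\mathbb Q_p$ with kernel $\mathbb Z_p$ that equals $e(-x)$ on $\mathbb Z[1/p]$. A *class* is a reduced residue class modulo a power of $p$, regarded as a subset of $\mathbb Z_p^\times$. Quotients $0/0$ are taken to be $0$.

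## 2. Decoupling inequalities modulo a prime power

We quote the $p$-adic form of the decoupling theorem for the moment curve [BDG]. It is proved, for $p>k$, in [JL, Corollary 6.22]; see also [Wo, Section 3].

**Proposition 1.** *Let $k\in\{3,4\}$, let $s=k(k+1)/2$, and let $K$ be a power of $p$. Given complex numbers $b_n$, indexed by $n\bmod K^k$, put*
$$S_\nu(\alpha)=\sum_{n\equiv\nu \bmod K}b_n\,e_p\Bigl(\frac{\alpha_1n+\dots+\alpha_kn^k}{K^k}\Bigr).$$
*Then, for every $\varepsilon'>0$,*
$$\Bigl\|\sum_{\nu\bmod K}S_\nu\Bigr\|_{2s}^{2s}\ll_{\varepsilon'}K^{\varepsilon'}\Bigl(\sum_{\nu \bmod K}\|S_\nu\|_{2s}^2\Bigr)^{s},$$
*where the norms are averages over $\alpha\in(\mathbb Z/K^k\mathbb Z)^k$.*

Let $W_\nu\ge0$ be numbers such that $S_\nu=0$ whenever $W_\nu=0$. Hölder's inequality turns Proposition 1 into
$$\frac{\|\sum_\nu S_\nu\|_{2s}^{2s}}{(\sum_\nu W_\nu)^{s-1}}\ll_{\varepsilon'}K^{\varepsilon'}\sum_\nu\frac{\|S_\nu\|_{2s}^{2s}}{W_\nu^{s-1}} .\tag{2.1}$$
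This is the form that we shall iterate.

## 3. Character sums as theta functions

Let $G$ be the group of affine maps of determinant $1$ of the plane $(x,\xi)$. Over $\mathbb Q_p$, the Schrödinger–Weil representation $\pi$ is a projective unitary representation of $G$ preserving Schwartz functions. It acts as follows.

| Image of $(x,\xi)$ | Action on $\Psi$ |
|---|---|
| $(x+l,\ \xi+v)$ | $e_p(vx)\Psi(x-l)$ |
| $(x,\ \xi+sx)$ | $e_p(sx^2/2)\Psi(x)$ |
| $\Delta_t(x,\xi)=(tx,\ \xi/t)$ | $\lvert t\rvert^{-1/2}\Psi(x/t)$ |
| $(x+s\xi,\ \xi)$ | Fourier multiplier $e_p(-s\xi^2/2)$ |

The same formulae hold over $\mathbb R$, with $e$ in place of $e_p$.

Let $\Gamma$ consist of the elements of $G(\mathbb Z[1/p])$ whose linear part is the identity modulo $4$. It is a lattice in $G(\mathbb R)\times G(\mathbb Q_p)$. Put
$$\Omega=\Gamma\backslash(G(\mathbb R)\times G(\mathbb Q_p)),$$
normalize Haar measure so that $\Omega$ has volume $1$, and write $\mathbb E$ for integration over $\Omega$.

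For a Schwartz function $\Psi$ on $\mathbb R\times\mathbb Q_p$, let $\vartheta(\Psi)=\sum_{m\in\mathbb Z[1/p]}\Psi(m,m)$. By Weil's theorem [We], $\vartheta\circ\pi(\gamma)$ is a unimodular multiple of $\vartheta$ for each $\gamma\in\Gamma$.

Fix a Schwartz function $w$ on $\mathbb R$. For $\omega=\Gamma g$ and a class $A$, define
$$\theta(A)=\theta_\omega(A)=\vartheta\bigl(\pi(g)(w\otimes\chi1_A)\bigr).$$
This is additive in $A$. It is defined up to a unimodular factor independent of $A$, which cancels in every expression below. Integrating first over the translations and using Parseval's identity gives
$$\mathbb E|\theta(A)|^2=\|w\|_2^2/b\qquad(A\text{ a class modulo } b).\tag{3.1}$$

Since $\chi$ is primitive and we may assume $q$ large, Postnikov's formula provides $a\in\mathbb Z_p^\times$ with
$$\chi(1+z)=e_p\bigl(aq^{-1}\log(1+z)\bigr)\qquad(z\in p\mathbb Z_p).\tag{3.2}$$
Put $y=q\xi$. Given $x_0\in\mathbb Z_p^\times$, use the coordinates
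$$X=x-x_0,\qquad Y=y-\frac a{x_0}+\frac{aX}{x_0^2}.$$
Define $g_1(s),\dots,g_4(s)\in G(\mathbb Q_p)$ to send $(X,Y)$, respectively, to
$$(X,\,Y+s),\quad (X,\,Y+sX),\quad \Bigl(\frac X{1+s},\,(1+s)Y\Bigr),\quad (X+sY,\,Y).$$
Let $g(\mathbf s)=g_1(s_1)\cdots g_4(s_4)$.

**Lemma 3.1.** *Let $b,f$ be powers of $p$ with $p\le b<f$, $f^2b\mid q$ and $q\mid b^3f$. Suppose that $s_j\in qf^{-1}b^{1-j}\mathbb Z_p$ for $1\le j\le4$. Put $c=a/x_0^3$ and*
$$P=q^{-1}\bigl(s_1X+\tfrac12s_2X^2+cs_3X^3-\tfrac12c^2s_4X^4\bigr).$$
*Then $P$ is constant modulo $\mathbb Z_p$ on each class $J\subset x_0+b\mathbb Z_p$ modulo $f$, and, up to a common unimodular factor,*
$$\theta_{\omega g(\mathbf s)}(J)=e_p(P(J))\,\theta_\omega(J).$$
*Every polynomial $P=\sum_{j=1}^4c_jX^j$ with $c_j\in f^{-1}b^{1-j}\mathbb Z_p$ arises in this way.*

**Proof.** The assertions about $P$ follow from the sizes of its coefficients.

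Expand $aq^{-1}\log(1+X/x_0)$ for $X\in b\mathbb Z_p$. As $q\mid b^3f$, the terms of degree at least four are constant modulo $\mathbb Z_p$ on $J$. Passing to the coordinates $(X,Y)$ conjugates away the linear and quadratic terms. It therefore suffices to compute the action of each $g_j(s_j)$ on
$$\Psi_J(X)=e_p(cX^3/3q)\,1_J .$$

For $j=1,2$ the claim is immediate. For $j=3$ the image is $\Psi_J((1+s_3)X)$. Since $s_3X\in f\mathbb Z_p$ and $s_3^2X^3\in q\mathbb Z_p$, this equals $e_p(cs_3X^3/q)\Psi_J(X)$.

For $j=4$, take $X_1\in J$ and put $\xi_1=cX_1^2/q$. The function $\Psi_J(X)e_p(-\xi_1X)$ is a constant multiple of
$$e_p\Bigl(\frac cq\Bigl(X_1(X-X_1)^2+\frac{(X-X_1)^3}3\Bigr)\Bigr)1_J ,$$
so it is invariant under translation by $q(bf)^{-1}\mathbb Z_p$. Hence the spectrum of $\Psi_J$ lies in $\xi_1+bfq^{-1}\mathbb Z_p$.

On that set $qs_4(\xi-\xi_1)^2\in\mathbb Z_p$, so the multiplier $e_p(-qs_4\xi^2/2)$ equals $e_p(qs_4\xi_1^2/2-qs_4\xi_1\xi)$. The image of $\Psi_J$ is thus
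$$e_p(qs_4\xi_1^2/2)\,\Psi_J(X-qs_4\xi_1)=e_p(-qs_4\xi_1^2/2)\,\Psi_J(X),$$
because $qs_4\xi_1\in q(bf)^{-1}\mathbb Z_p$. This is the required phase. ∎

## 4. The basic moment inequalities

Let $\eta>0$ be small in terms of $\varepsilon$, and let $K$ be the largest power of $p$ not exceeding $q^\eta$. We write $A\lessapprox B$ for $A\ll K^CB$ with an absolute constant $C$. Through Section 8, implied constants may depend on finitely many Schwartz seminorms of $w$.

Suppose that
$$q^{3/10+\varepsilon}\le d\le Kq^{1/3}.\tag{4.1}$$
Put $Q=q/d$, $d_0=K^{-12}d$ and $d_1=K^3d$. Choose a power $f$ of $p$, and a number $D$ of the form $dK^{-i}$, with
$$K^4q^{1/3}\le f<K^5q^{1/3},\qquad K^{-3}Q\le D^3<Q .\tag{4.2}$$
Then
$$K^3\mid D\mid d_0,\qquad d_1\mid f,\qquad f^2d_0\mid q,\qquad q\mid D^3f,\qquad D\ge K^{-2}q^{2/9}.$$

The letters $\tau,\sigma,J$ will denote classes modulo $d_0,d_1,f$, respectively. Fix an integer $h$ prime to $p$, and define
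$$R(A)=\sum_{J\subset A}|\theta(J)|^2,\qquad W(A)=\sum_{\sigma\subset A}|\theta(\sigma)|^2,\qquad F(A)=\sum_{\sigma\subset A}\theta\bigl((1+dh)\sigma\bigr)\overline{\theta(\sigma)} .$$
Note that $|F(\tau)|\le W(\tau)$.

Call $\tau$ *minor* if $R(\tau)\le K^5/d_0$, and *major* otherwise. This classification depends on $\omega$. Let $F^*(A)$ and $W^*(A)$ be the sums of $F(\tau)$ and $W(\tau)$ over minor $\tau\subset A$.

**Proposition 2.** *For every $\tau$,*
$$\mathbb E\,\frac{W(\tau)^{10}}{R(\tau)^9}\lessapprox\frac1{d_0}.$$

**Proof.** Let $A=x_0+b\mathbb Z_p$ be a class with $d_1\le b\le K^{-15}f$. Lemma 3.1 applies with
$$P=K^{-4}\sum_{j=1}^4\alpha_j(X/b)^j\qquad(\alpha_j\in\mathbb Z).$$
The corresponding right translation preserves the measure on $\Omega$. It also preserves $|\theta(J)|$ for $J\subset A$.

Average over $\alpha$ and apply (2.1) with $k=4$, taking as weights the values of $R$ on the classes $A'\subset A$ modulo $Kb$. We obtain
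$$\mathbb E\,\frac{|\theta(A)|^{20}}{R(A)^9}\ll K^{\varepsilon'}\sum_{A'}\mathbb E\,\frac{|\theta(A')|^{20}}{R(A')^9}.$$

Start from $A=\sigma$ and iterate until the modulus exceeds $K^{-15}f$. There are at most $2/\eta$ steps, so with $\varepsilon'=\eta/2$ the total loss is $O(K)$. On the final classes Cauchy's inequality gives $|\theta(A)|^2\le K^{15}R(A)$. By (3.1),
$$\mathbb E\,\frac{|\theta(\sigma)|^{20}}{R(\sigma)^9}\lessapprox\mathbb E R(\sigma)\ll\frac1{d_1}.$$
Since $\tau$ contains $K^{15}$ classes $\sigma$, the proposition follows. ∎

**Proposition 3.** *Let $A_0=1+D\mathbb Z_p$. Then*
$$\mathbb E\,\frac{|F^*(A_0)|^{12}}{W^*(A_0)^5}\lessapprox\frac1{Dd^6}.$$

**Proof.** Let $A=x_0+b\mathbb Z_p\subset A_0$, where $b=DK^i<d_0$. Apply Lemma 3.1 with
$$P=\frac1{d_1}\sum_{j=1}^3\frac{\alpha_jX^{j+1}}{(j+1)b^j}\qquad(\alpha_j\in\mathbb Z).$$
This polynomial is constant modulo $\mathbb Z_p$ on each $\sigma\subset A$. Hence $R(\tau)$, $W(\tau)$ and the set of minor classes in $A$ are unchanged.

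For $x\in A$ put $n=X/b$. As $K^3b\mid d$ and $x\equiv1 \pmod{K^3}$,
$$P(X+dhx)-P(X)\equiv dhx\,P'(X)\equiv\frac{h(\alpha_1n+\alpha_2n^2+\alpha_3n^3)}{K^3}\pmod{\mathbb Z_p}.$$
Thus the terms of $F^*(A)$ are multiplied by the phases of Proposition 1 with $k=3$. Averaging over $\alpha$ and using (2.1) gives
$$\mathbb E\,\frac{|F^*(A)|^{12}}{W^*(A)^5}\ll K^{\varepsilon'}\sum_{A'}\mathbb E\,\frac{|F^*(A')|^{12}}{W^*(A')^5},$$
where $A'\subset A$ runs over the classes modulo $Kb$.

Iterate down to the $d_0/D$ classes $\tau\subset A_0$. If $\tau$ is minor then, at $\tau$,
$$\frac{|F|^{12}}{W^5}\le W^7\le R^7+\frac{W^{10}}{R^3}\le\Bigl(\frac{K^5}{d_0}\Bigr)^6\Bigl(R+\frac{W^{10}}{R^9}\Bigr).$$
By (3.1) and Proposition 2, each $\tau$ contributes $\lessapprox d_0^{-7}$. ∎

## 5. An application: character sums with a difference

For $M>0$ and any power $d$ of $p$, put
$$\Sigma_w(d)=\frac1M\sum_{r\bmod d}\Bigl|\sum_{m\equiv r \bmod d}\chi(m)w\Bigl(\frac mM\Bigr)\Bigr|^2,\qquad \Sigma_w(\infty)=\frac1M\sum_{p\nmid m}\Bigl|w\Bigl(\frac mM\Bigr)\Bigr|^2 .$$

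**Theorem 1.** *For each $\varepsilon>0$ there are $\delta>0$ and a Schwartz seminorm $\|\cdot\|$ such that*
$$\Sigma_w(d)=\Sigma_w(\infty)+O\bigl(\|w\|^2q^{-\delta}\bigr)$$
*whenever $d\ge q^{3/10+\varepsilon}$ and $0<M\le q^{1/2}$.*

The decay of $w$ gives at once
$$\Sigma_w(d)-\Sigma_w(\infty)\ll M/d\qquad(M\le d).\tag{5.1}$$
Large $d$ are covered by the following classical estimate.

**Lemma 5.1.** *If $M\le q^{1/2}$ and $d\ge p$, then $\Sigma_w(d)-\Sigma_w(\infty)\ll(q/d^3)^{1/2}+q^{-1}$.*

**Proof.** The difference equals
$$\frac1M\sum_{k\ne0,\ d\mid k}\ \sum_m\chi(m+k)\overline\chi(m)\,w\Bigl(\frac{m+k}M\Bigr)\overline w\Bigl(\frac mM\Bigr).$$
Terms with $|k|\ge q/p$ contribute $O(q^{-1})$. For the others, write $q/(k,q)=p^\nu$, so that $\nu\ge2$.

By (3.2), $\chi(m+k)\overline\chi(m)=e_p(\Phi(m)/p^\nu)$ for $p\nmid m$. Here $\Phi$ is a Laurent series over $\mathbb Z_p$, and $\Phi'(m)$ is a unit multiple of $1/(m(m+k))$. Consider the complete sum of this function twisted by $e_p(-nm/p^\nu)$. Splitting it into classes modulo $p^{\lceil\nu/2\rceil}$ leaves only the terms with $\Phi'(m)\equiv n \pmod{p^{\lfloor\nu/2\rfloor}}$. So it is $O(p^{\nu/2})$, and it vanishes for $n=0$.

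By Poisson summation, the sum over $m$ is therefore $O((q/d)^{1/2}(1+|k|/M)^{-2})$. Summing over $k$ proves the lemma. ∎

Fix a compact neighbourhood $U$ of the identity in $G(\mathbb R)$, so small that the coefficients of every element of $UU^{-1}$ are within $1/2$ of those of the identity. For $u\in U$ put
$$w_u=\pi(u)w,\qquad \omega_u=\Gamma(\Delta_Mu,1).$$
The functions $w_u$ form a bounded set of Schwartz functions, and
$$\theta_{\omega_u}(A)=M^{-1/2}\sum_{m\in A\cap\mathbb Z}\chi(m)w_u(m/M).\tag{5.2}$$
Write $\overline\Sigma(d)=\int_U\Sigma_{w_u}(d)\,du$. The next three sections prove the following.

**Proposition 4.** *Assume (4.1) and $d/K\le M\le q^{1/2}$. Then, for each $h$ prime to $p$,*
$$\int_U\bigl|F(\mathbb Z_p^\times)\bigr|\,du\ll K^{-4}\bigl(1+\overline\Sigma(d_1)\bigr),$$
*where $F$ is evaluated at $\omega_u$.*

**Proof of Theorem 1, assuming Proposition 4.** Expanding the squares in classes modulo $d_1$ shows that $\Sigma_{w_u}(d)-\Sigma_{w_u}(pd)$ is the sum of $F(\mathbb Z_p^\times)$ over reduced $h\bmod K^3$. By Proposition 4, or by (5.1) if $M<d/K$,
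$$\int_U|\Sigma_{w_u}(d)-\Sigma_{w_u}(pd)|\,du\ll K^{-1}\bigl(1+\overline\Sigma(K^3d)\bigr)$$
in the range (4.1).

Let $Z$ be the supremum of $\overline\Sigma(d)$ over $d\ge q^{3/10+\varepsilon}$, which is finite. Let $E(w)=\Sigma_w(d)-\Sigma_w(\infty)$. Sum the last estimate over successive moduli, and use Lemma 5.1 beyond $Kq^{1/3}$. For every $d\ge q^{3/10+\varepsilon}$ this gives
$$\int_U|E(w_u)|\,du\ll K^{-1}(1+Z)\log q .\tag{5.3}$$
Since $\Sigma_{w_u}(\infty)\ll1$, it follows that $Z\ll1$. Thus the integral in (5.3) is $O(K^{-1}\log q)$.

Sobolev's inequality bounds $|E(w)|$ by the $L^1(U)$ norms of finitely many left-invariant derivatives of $u\mapsto E(\pi(u)w)$. As $E$ is a Hermitian form, polarization expresses each derivative as a combination of functions $E(\pi(u)w')$. Each $w'$ is the image of $w$ under a fixed differential operator with polynomial coefficients. Applying (5.3) to these $w'$ proves the theorem with $\delta=\eta/2$. ∎

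## 6. The major arcs

We begin with a count that will also be used in Section 7.

**Lemma 6.1.** *Let $b$ be a power of $p$, let $c$ be a unit modulo $b$, and let $k\in\{2,3\}$. The congruence $mt^k\equiv cn\pmod b$ has $O(XY)$ solutions with $0<|m|\le X$, $0<|n|\le Y$ and $t$ a unit modulo $b$.*

**Proof.** If $g=(m,b)$ then $g\mid n$, and there are at most $3g$ choices of $t$. Hence there are at most $\sum_{g\mid b}12XY/g$ solutions. ∎

**Lemma 6.2.** *Under the hypotheses of Proposition 4, at every $\omega_u$ one has*
$$\sum_{\tau\ \mathrm{major}}W(\tau)\ll K^{-4}.$$

**Proof.** Suppose first that $M<f$. By (5.2) and Cauchy's inequality,
$$|\theta(J)|^2\ll M^{-1}\sum_{m\in J\cap\mathbb Z}(1+|m|/M)^{-2}.$$
As $M\ge d_0$, this gives $R(\tau)\ll1/d_0$, and no class is major. We may therefore assume $M\ge f$.

Put $f_1=q/f^2$ and $\rho=f_1/d_0$. Give $\mathbb R^2$ the norm
$$\|\mathbf v\|=\max\Bigl(\frac{f|v_1|}M,\ \frac{M|v_2|}{ff_1}\Bigr),$$
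whose unit ball has area $4f_1$. For an integer $r\in\tau$, let $\Lambda_r\subset\Lambda_\tau$ be the lattices in $\mathbb Z^2$ defined by $r^2v_2\equiv av_1$, modulo $f_1$ and modulo $d_0$ respectively. Let $\lambda_r$ and $\lambda_\tau$ be their first minima. A lattice of covolume $V$ and first minimum $\lambda$ has $O(1+z/\lambda+z^2f_1/V)$ points of norm at most $z$.

On $J=r+f\mathbb Z_p$, formula (3.2) shows that $\chi(r+fz)$ is a quadratic phase in $z$, with leading coefficient $-a/(2r^2f_1)$. Weyl differencing and Poisson summation give
$$|\theta(J)|^2\ll\frac1f\sum_{\mathbf v\in\Lambda_r}(1+\|\mathbf v\|)^{-3}\ll\frac1f\Bigl(1+\frac1{\lambda_r}\Bigr).$$

Take $\mathbf v\ne0$ and put $g=(v_1,\rho)$. The proportion of $r\in\tau$ for which $\mathbf v\in\Lambda_r$ is at most $g/\rho$. It is zero unless $\mathbf v/g\in\Lambda_\tau$. Consequently
$$d_0R(\tau)\ll1+\sum_{g\mid\rho}\ \sum_{\substack{\mathbf v\in\Lambda_\tau\\0<\|\mathbf v\|<1}}\frac1{\rho\|\mathbf v\|}\ll(\log q)^2\Bigl(1+\frac1{\rho\lambda_\tau}\Bigr).\tag{6.1}$$
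A major class must therefore have $\lambda_\tau\le\lambda_0$, for some $\lambda_0\asymp(\log q)^2/(\rho K^5)$.

Since $f\le M\le q/f$, every nonzero vector of $\Lambda_\tau$ on a coordinate axis has norm at least $1/\rho>\lambda_0$. By Lemma 6.1, for $z\le\lambda_0$ there are thus $O(f_1z^2)$ classes with $\lambda_\tau\le z$. Dyadic summation in (6.1) yields
$$\sum_{\tau\ \mathrm{major}}R(\tau)\ll\frac{(\log q)^2}{d_0\rho}\,f_1\lambda_0\ll\frac{(\log q)^4}{\rho K^5}.$$
Finally $W(\tau)\le(f/d_1)R(\tau)\le\rho R(\tau)$, by Cauchy's inequality and (4.2). ∎

## 7. The second spacing problem

We keep the hypotheses of Proposition 4. For a unit $t$ modulo $D$, consider the arc
$$C_t=\{(x,y)\in\mathbb Z_p^2:\ x\equiv t \bmod D,\quad xy\equiv a \bmod Q\}.$$
Let $\mu(t)\ge1$ be the number of maps
$$(x,y)\mapsto(x+l,\ y+jx+v)\tag{7.1}$$
that take $C_t$ into the set $xy\equiv a\pmod Q$, where $l,j,v$ are integers satisfying
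$$p\mid l,\qquad|l|\le M,\qquad|j|\le q/M^2,\qquad|v|\le q/M .\tag{7.2}$$

**Lemma 7.1.** *One has $\sum_t\mu(t)\lessapprox D$.*

**Proof.** The condition on (7.1) is that
$$H(x)=jx+v+\frac ax-\frac a{x+l}$$
vanish modulo $Q$ at $x=t+Dz$, for all $z\in\mathbb Z_p$. Now $x(x+l)H(x)$ is a polynomial of degree at most three in $z$, and $p\ge5$. So its coefficients are divisible by $Q$, and hence so are the Taylor coefficients of $H(t+Dz)$. As $D^3\mid Q$,
$$D\mid H''(t),\qquad D^2\mid H'(t),\qquad D^3\mid H(t).$$
Since $p\mid l$, the first condition gives $l=Dl_1$. The second then gives $j=Dj_1$, with
$$j_1t^3\equiv2al_1\pmod D .\tag{7.3}$$
For given $t,l,j$, the integer $v$ is determined modulo $Q$. It has $O(K)$ possible values, because $q/M\le KQ$.

Suppose $j\ne0$. Then $l\ne0$, since otherwise $D^2\le|j|\le K^2q^{2/5}$, whereas $D\ge K^{-2}q^{2/9}$. By (7.3) and Lemma 6.1, the number of triples $(t,l,j)$ is
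$$\ll\frac MD\cdot\frac q{M^2D}\le\frac{KQ}{D^2}\lessapprox D.$$

Suppose $j=0$. Then $l=D^2l_2$, and the condition on $H(t)$ gives $v=D^2v_2$, with
$$v_2t^2\equiv-al_2\pmod D.$$
The case $l=0$ contributes $O(KD)$. If $v=0$ then $D^3\mid l$, which forces $l=0$. By Lemma 6.1, the case $lv\ne0$ contributes $O(q/D^4)=O(D)$. ∎

## 8. The large sieve step

We now prove Proposition 4. Let
$$\Xi(\omega)=\frac{|F^*(A_0)|^{12}}{W^*(A_0)^5}$$
be the function of Proposition 3. Each arc of the character sum will determine the values of $\Xi$ on a set of known measure, and Lemma 7.1 will control the overlap of these sets.

Take $x_0=1$ in Section 3. For a fixed reduced residue $t_0\bmod p$, put
$$\mathcal B=\bigl\{\Delta_t\,g(\mathbf s):\ t\in t_0+p\mathbb Z_p,\ \ s_j\in QD^{1-j}\mathbb Z_p\ \ (1\le j\le4)\bigr\}.$$

*The values of $\Xi$.* For such $\mathbf s$, Lemma 3.1 applies with $b=D$, and $P$ is constant modulo $\mathbb Z_p$ on each class modulo $d$ in $A_0$. Also $\pi(\Delta_t)(\chi1_J)=\overline\chi(t)\chi1_{tJ}$. Hence
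$$\Xi\bigl(\Gamma(\Delta_Mu,\ \Delta_tg(\mathbf s))\bigr)=\frac{|F^*(tA_0)|^{12}}{W^*(tA_0)^5},\tag{8.1}$$
the right side being evaluated at $\omega_u$.

*The measure.* Let $\mathcal K\subset G(\mathbb Q_p)$ be the group preserving $\mathbb Z_p^2$ in the coordinates $(x,y)$. Its translation part is $\mathbb Z_p\times q^{-1}\mathbb Z_p$ in the coordinates $(x,\xi)$, and its linear part is conjugate to $SL_2(\mathbb Z_p)$ by an element of $GL_2(\mathbb Q_p)$. So its Haar measure is $\asymp q$.

The generators of $g_1,\dots,g_4$ are
$$\partial_Y,\qquad X\partial_Y,\qquad Y\partial_Y-X\partial_X,\qquad Y\partial_X .$$
The generator of $\Delta_t$ has $\partial_X$-component $1+X$. These five vector fields form a $\mathbb Z_p$-basis of the Lie algebra of $\mathcal K$. Since all $s_j$ lie in $p\mathbb Z_p$, the inverse function theorem shows that $(t,\mathbf s)$ are coordinates on $\mathcal B$, in which Haar measure is $\asymp q\,dt\,d\mathbf s$. The part of $\mathcal B$ with $t$ in a given class modulo $D$ therefore has measure
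$$\asymp qD^5/Q^4.\tag{8.2}$$

*The overlap.* The arc $C_1$ is given by $X\in D\mathbb Z_p$ and $Y\equiv aX^2/(1+X)\pmod Q$. Each $g_j(s_j)$ changes $X$ on this set by a multiple of $Q/D$, and $Y$ by a multiple of $Q$. It therefore preserves $C_1$, and so $\Delta_tg(\mathbf s)C_1=C_t$.

Suppose that $\gamma\in\Gamma$ takes a point of $\Delta_MU\times\mathcal B$ with parameter $t$ to one with parameter $t'$. Then $\gamma\in\mathcal K$, so $\gamma$ has integer coefficients in the coordinates $(x,y)$. Moreover $\gamma C_t=C_{t'}$.

In the real coordinates $(x/M,\,My/q)$, the coefficients of $\gamma$ are within $1/2$ of those of the identity. As $M^2\le q$ and $t\equiv t'\pmod p$, the map $\gamma$ has the form (7.1) and satisfies (7.2). There are thus at most $\mu(t)$ such $\gamma$.

It follows that the integral of $\Xi/\mu(t)$ over $\Delta_MU\times\mathcal B$ is at most $\mathbb E\,\Xi$. Summing over $t_0$ and using (8.1), (8.2) and Proposition 3, we obtain
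$$\int_U\sum_{t}\frac{|F^*(tA_0)|^{12}}{\mu(t)W^*(tA_0)^5}\,du\lessapprox\frac{Q^4}{qD^5}\cdot\frac1{Dd^6}=\frac{q^3}{d^{10}D^6}.$$
Here $t$ runs over the units modulo $D$.

We have $\int_U\sum_tW^*(tA_0)\,du\le\overline\Sigma(d_1)$. Hölder's inequality with exponents $12$, $12/5$ and $2$, followed by Lemma 7.1, now gives
$$\begin{aligned}\int_U\sum_t|F^*(tA_0)|\,du&\lessapprox\Bigl(\frac{q^3}{d^{10}D^6}\Bigr)^{1/12}\,\overline\Sigma(d_1)^{5/12}\Bigl(\sum_t\mu(t)^{1/6}\Bigr)^{1/2}\\&\lessapprox\Bigl(\frac{q^3}{d^{10}}\Bigr)^{1/12}\,\overline\Sigma(d_1)^{5/12}.\end{aligned}$$
By (4.1), the first factor is at most $q^{-5\varepsilon/6}$. If $\eta$ is small enough, the minor classes thus contribute $O(K^{-4}(1+\overline\Sigma(d_1)))$. The major classes are covered by Lemma 6.2, since $|F(\tau)|\le W(\tau)$. This proves Proposition 4, and with it Theorem 1. ∎

## 9. Applications to the mean square of $L(\tfrac12+it,\chi)$

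For a primitive character $\chi'$ modulo $q$, put
$$S(\chi';w,M)=M^{-1/2}\sum_m\chi'(m)w(m/M).$$
Orthogonality and Poisson summation give, respectively,
$$\frac1{\varphi(d)}\sum_{\psi\bmod d}|S(\chi\psi;w,M)|^2=\Sigma_w(d)\tag{9.1}$$
and
$$|S(\chi';w,M)|=|S(\overline{\chi'};\widehat w,q/M)|.\tag{9.2}$$
Every $\chi\psi$ is primitive, as $d<q$. Thus (9.2) makes Theorem 1 available for $M>q^{1/2}$ as well, with $\overline\chi$ and $\widehat w$ in place of $\chi$ and $w$.

**The proof of Theorem 2.** Choose a smooth $V\ge0$, supported in $[1/2,2]$, with $\sum_{j\in\mathbb Z}V(x/2^j)=1$ for $x>0$. Then
$$L(\tfrac12+it,\chi\psi)=\sum_{j\ge0}\sum_m\chi\psi(m)\,m^{-1/2-it}\,V(m/2^j).$$
By (9.2), the terms with $2^j>q$ contribute $O(1)$.

Let $\delta'>0$ be small. Divide the remaining $j$ into $O(1/\delta')$ blocks, each consisting of at most $\delta'\log_2q$ consecutive integers. Up to a unimodular factor, a block contributes $S(\chi\psi;w,M)$, where $1\le M\le q$ and
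$$w(x)=x^{-1/2-it}\sum_{0\le i<i_0}V(x/2^i),\qquad 2^{i_0}\le q^{\delta'}.$$
The seminorms of $w$ and $\widehat w$ occurring in Theorem 1 are $\ll q^{O(\delta')}$. For small enough $\delta'$, its error term is therefore $O(1)$.

We also have
$$|w(x)|\le x^{-1/2},\qquad|\widehat w(y)|\ll\sum_{i\ge0}2^{i/2}(1+2^i|y|)^{-2}\ll|y|^{-1/2}(1+|y|)^{-1}.$$
So the diagonal term is $O(\log q)$, whether we use $w$ or $\widehat w$. By (9.1), each block has mean square $O(\log q)$ over the coset. There are $O(1)$ blocks, and the triangle inequality completes the proof. ∎

**The proof of Theorem 3.** We may write $\phi(t)=\int_0^\infty w(x)x^{-1/2+it}dx$ with $w\in C_c^\infty(0,\infty)$. As a function of $M$, the sum $S(\chi\psi;w,M)$ vanishes near $0$ and decays rapidly at infinity. By analytic continuation, its Mellin transform on the imaginary axis is $L(\frac12+it,\chi\psi)\phi(t)$. Plancherel's theorem and (9.1) give
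$$\frac1{2\pi}\int I(t;\chi,d)|\phi(t)|^2dt=\int_0^\infty\Sigma_w(d)\,\frac{dM}M,\qquad\frac1{2\pi}\int|\phi(t)|^2dt=\|w\|_2^2 .$$

For any fixed Schwartz function $w$,
$$\Sigma_w(\infty)=\begin{cases}(1-\frac1p)\|w\|_2^2+O(1/M)&\text{if }M\ge1,\\ O(M)&\text{if }M\le1.\end{cases}$$
Use (5.1) for $M\le1$ and Theorem 1 for $1\le M\le q^{1/2}$. After decreasing $\delta$, we find
$$\int_0^{q^{1/2}}\Sigma_w(d)\,\frac{dM}M=\frac12\Bigl(1-\frac1p\Bigr)\|w\|_2^2\log q+c(w)+O(q^{-\delta}),$$
where $c(w)$ depends only on $w$ and $p$. By (9.2), the range $M\ge q^{1/2}$ gives the same expression with $\widehat w$ in place of $w$. Adding the two proves (1.1).

For (1.2), choose $\phi$ with no zero on $[A,B]$, and consider the finite measures
$$\frac{I(t;\chi,d)\,|\phi(t)|^2}{(1-1/p)\log q}\,dt .$$
Polarizing (1.1) with $e^{ixt}\phi(t)$ and $\phi(t)$ shows that their Fourier transforms converge pointwise to that of $|\phi(t)|^2dt$. By Lévy's continuity theorem, the measures converge weakly. Integrating $1_{[A,B]}|\phi|^{-2}$ against them gives (1.2). ∎

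**Remark.** In the range $q^{3/10+\varepsilon}\le d\le q^{2/5}$ we do not obtain an asymptotic formula at a single value of $t$. That would require cancellation in the correlation of two blocks of very different lengths. In Theorem 2 these correlations are bounded by the triangle inequality, and in Theorem 3 the integration over $t$ removes them.
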